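\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{assumption}[proposition]{Assumption}
\newtheorem{example}[proposition]{Example}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{claim}{Claim}[proposition]
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Orb}{\mathbf{O}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\tr}{\mathrm{tr}}

\title{On complete families of nilpotent matrices\\ of constant Jordan type}
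\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Clifford modules give families of square-zero matrices of maximal rank
parameterized by quadrics. We prove that no projective variety, whatever its
degree and its singularities, does better than an odd-dimensional quadric.
More precisely, we show that:
\begin{itemize}
\item a complete variety in the projectivized orbit of square-zero
$2m\times 2m$ matrices of rank $m$ has dimension at most $2\log_2m+1$, and this
value is attained whenever $m$ is a power of two;
\item logarithmic bounds also hold for nilpotent matrices whose Jordan blocks all
have the same size, and for square-zero matrices with a fixed number of blocks of
size one.
\end{itemize}
The best general bound previously available, as far as we know, is linear in $m$.
\end{abstract}

\section*{Introduction}

Let $U$ be a complex vector space of dimension $\rho$, let
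$\lambda\neq(1^\rho)$ be a partition of $\rho$, and let
$\Orb_\lambda\subset\End(U)$ be the set of nilpotent endomorphisms of Jordan type
$\lambda$. Its projectivization $\PP(\Orb_\lambda)$ is a homogeneous
quasi-projective variety, which is complete only for matrices of rank one. We are
concerned with the number
$$
c(\lambda)=\max\{\dim(X): X\subseteq\PP(\Orb_\lambda)\mbox{ is a complete subvariety}\}.
$$
The basic case is $\lambda=(2^m)$, that of the matrices whose kernel equals their
image. Here $\PP(\Orb_\lambda)$ has dimension $2m^2-1$. Computing $c(\lambda)$ in
this case is a nonlinear form of the Hurwitz--Radon problem on anticommuting
matrices.

\subsection*{Linear spaces and quadrics}
Linear spaces of matrices of constant rank were studied by R.~Westwick
\cite{westwick}, by D.~Eisenbud and J.~Harris \cite{eisenbud-harris}, and by
B.~Ilic and J.~M.~Landsberg \cite{ilic-landsberg}. The theory of modules of
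constant Jordan type is due to J.~F.~Carlson, E.~M.~Friedlander and J.~Pevtsova
\cite{cfp}. For an $n$-dimensional complete variety
$X\subseteq\PP(\Orb_{(2^m)})$, two cases are classical:
\begin{itemize}\renewcommand{\labelitemi}{\checkmark}
\item if $X$ is a linear space, then $U$ is a free module over an exterior algebra
on $n+1$ generators, so that $2^n$ divides $m$ (see \cite{aah});
\item for $n$ odd, the spinor bundle realizes a smooth quadric as such an $X$, with
$m=2^{(n-1)/2}$ (see \cite{beh} and \cite{ottaviani}).
\end{itemize}
The same powers of two occur in the conjecture of R.-O.~Buchweitz, G.-M.~Greuel and
F.-O.~Schreyer \cite{bgs} on the size of matrix factorizations. Recent progress on
that conjecture, for Ulrich bundles on smooth hypersurfaces, can be found in
\cite{lrt} and \cite{ktheory}.

For an arbitrary $X$ no algebra of bounded dimension acts on $U$ in an evident way.
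Integrality of Chern numbers is of little use as well, since the degree of $X$ is not
bounded. The only general estimate we are aware of comes from R.~Lazarsfeld's theorem
on maps of constant rank \cite{lazarsfeld-applications}, and it gives $n\leq 2m$.

\subsection*{Arbitrary varieties}
Our first goal is to show that the quadrics are extremal among all projective
varieties. We prove the following (Theorem \ref{thm: main} and Example
\ref{ex: clifford}).
\begin{itemize}\renewcommand{\labelitemi}{\maltese}
\item For every $m$ we have $c((2^m))\leq 2\log_2m+1$, with equality when $m$ is a
power of two.
\item If two $m\times m$ matrices of linear forms define an exact $2$-periodic
complex at every point of an $n$-dimensional projective variety, then
$n\leq 2\log_2m$. This too is sharp when $m$ is a power of two.
\end{itemize}
The proof has two ingredients. The first is a binomial inequality for linear exact
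complexes. It belongs to the Boij--S\"oderberg theory of D.~Eisenbud and
F.-O.~Schreyer \cite{eisenbud-schreyer} (see also \cite{eisenbud-erman}). To have it
on an arbitrary variety we use Frobenius and line bundles on $(\PP^1)^n$, following
L.~Ma \cite{ma} and S.~B.~Iyengar, L.~Ma and M.~E.~Walker \cite{imw}.

Applied to the complex defined by the matrix itself, this inequality says nothing.
The second ingredient is to apply it to the complex of commutators and
anticommutators with the matrix. There the identity and the trace each give a
contribution, and the sharp constant comes from proving that the two contributions
are independent.

\subsection*{Other Jordan types}
Our second goal is to extend the logarithmic bound (Propositions
\ref{prop: rectangular} and \ref{prop: square zero}).
\begin{itemize}\renewcommand{\labelitemi}{\maltese}
\item If $\lambda=(d^m)$, then $c(\lambda)\leq 2\log_2\rho+O(\log\log\rho)$,
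uniformly in $d\geq2$.
\item If $\lambda=(2^m,1^s)$, then $c(\lambda)<2(s+1)^2\log_2(2\rho)$.
\end{itemize}
We do not claim that these two estimates are optimal. Nor do we determine
$c((2^m))$ for the values of $m$ that are not powers of two.

\subsection*{Organization of the paper}
Section \ref{sec: tools} fixes the notation and collects some standard tools.
Section \ref{sec: complexes} contains two inequalities for exact complexes.
The main theorem is proved in Section \ref{sec: main}, and the other Jordan types
are treated in Section \ref{sec: other}. Examples are given in Section
\ref{sec: examples}. In Section \ref{sec: summary} we summarize the results and draw
two geometric consequences.

\section{Basic tools}\label{sec: tools}
Varieties are reduced and irreducible and, unless otherwise stated, defined over
$\CC$. A complex of vector bundles is called \emph{exact} if it is exact on the
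fiber over every point. Its kernels are then subbundles, and it stays exact after
any pull-back.

\subsection{Families of matrices}
\begin{definition}
Let $X$ be a projective variety and $L$ an ample line bundle on $X$. A \emph{family
of type $\lambda$} on $(X,L)$ is a map $\varphi:U\otimes\O_X\rightarrow U\otimes L$
which is nilpotent of Jordan type $\lambda$ at every point.
\end{definition}
Since $\lambda\neq(1^\rho)$, the entries of $\varphi$ generate $L$. Hence they define
a finite morphism $X\rightarrow\PP(\Orb_\lambda)$. Conversely, a complete subvariety
of $\PP(\Orb_\lambda)$ carries a tautological family. So $c(\lambda)$ is the largest
dimension of a variety carrying a family of type $\lambda$.

\begin{lemma}\label{lem: cover}
Let $L$ be ample and globally generated on a projective variety $X$ of dimension
$n\geq1$. There are a variety $X'$ and finite surjective morphisms
$\mu:X'\rightarrow X$ and $\nu:X'\rightarrow(\PP^1)^n$ such that
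$\mu^\ast L\simeq\nu^\ast\O(1,\ldots,1)$.
\end{lemma}
\begin{proof}
A general choice of $n+1$ sections of $L$ gives a finite morphism
$X\rightarrow\PP^n$. The quotient map
$(\PP^1)^n\rightarrow\mathrm{Sym}^n(\PP^1)=\PP^n$ is finite and pulls $\O(1)$ back to
$\O(1,\ldots,1)$. Take for $X'$ an $n$-dimensional irreducible component of
$X\times_{\PP^n}(\PP^1)^n$, with its reduced structure.
\end{proof}

Families pull back to families under finite morphisms. Therefore, in proving upper
bounds for $c(\lambda)$, we can keep the following:
\begin{assumption}\label{ass: cover}
$X$ is a projective variety of dimension $n\geq1$, the morphism
$\nu:X\rightarrow(\PP^1)^n$ is finite and surjective of degree $e$, and
$L=\nu^\ast\O(1,\ldots,1)$. In particular $L^n=e\,n!$. For
$a=(a_1,\ldots,a_n)\in\ZZ^n$ we write $\O_X(a)=\nu^\ast\O(a)$.
\end{assumption}

\subsection{Asymptotic cohomology}
\begin{lemma}\label{lem: asymptotic}
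Let Assumption \ref{ass: cover} hold over any algebraically closed field, and fix
$a\in\ZZ^n$. As $q\rightarrow\infty$,
$$
h^i(X,\O_X(qa))=
\begin{cases}
e\,q^n\,|a_1\cdots a_n|+O(q^{n-1}) & \mbox{if exactly $i$ entries of $a$ are negative,}\\
O(q^{n-1}) & \mbox{otherwise.}
\end{cases}
$$
In particular, if an entry of $a$ is zero, then all the $h^i$ are $O(q^{n-1})$.
\end{lemma}
\begin{proof}
The sheaf $\nu_\ast\O_X$ has rank $e$. So for some integer $k$ there is an exact
sequence
$$
0\rightarrow\O(-k,\ldots,-k)^{\oplus e}\rightarrow\nu_\ast\O_X\rightarrow\mathcal{T}\rightarrow0,
$$
with $\mathcal{T}$ supported in dimension at most $n-1$. We have
$h^i(\mathcal{T}\otimes\O(qa))=O(q^{n-1})$ for all $i$ (see
\cite[Example~1.2.33]{lazarsfeld-positivity}; the argument does not depend on the
characteristic). The statement now follows from the K\"unneth formula.
\end{proof}

\subsection{Reduction to positive characteristic}\label{sec: reduction}
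Each inequality of Section \ref{sec: complexes} depends on finitely many vector
bundles and maps, on the ranks of these maps, and on the vanishing of finitely many
\v{C}ech classes. These data, together with $X$ and $\nu$, are defined over a
finitely generated subring of $\CC$. After localizing that ring, all the hypotheses
hold on its geometric fibers. It is therefore enough to prove the inequalities over
an algebraically closed field of characteristic $p>0$.

In that setting $q$ runs through the powers of $p$, and $\Fr:X\rightarrow X$ denotes
the absolute Frobenius morphism $f\mapsto f^q$. Thus $\Fr^\ast L=L^q$.

\section{Two inequalities for exact complexes}\label{sec: complexes}
In this section Assumption \ref{ass: cover} is in force.

\subsection{Linear complexes}
Suppose given vector spaces $V_j$ and vector bundles $Z_j$, for $j\in\ZZ$, with exact
sequences
\begin{equation}\label{eq: syzygies}
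0\rightarrow Z_{j+1}\otimes L^{-1}\rightarrow V_{j+1}\otimes L^{-1}\rightarrow Z_j\rightarrow0 .
\end{equation}
Composing $n$ connecting homomorphisms, we obtain maps
$$
\partial^n:H^0(X,Z_j)\longrightarrow H^n(X,Z_{j+n}\otimes L^{-n}).
$$

\begin{proposition}\label{prop: linear}
For each $j$ let $A_j$ and $B_j$ be vector spaces, possibly zero, and let
$$
\alpha_j:A_j\otimes\O_X\rightarrow Z_j,\qquad
\beta_j:Z_{j+n}\rightarrow B_j\otimes L^{-1}
$$
be respectively injective and surjective on every fiber. Assume that the composition
\begin{equation}\label{eq: tau}
\tau_j=\beta_j\circ\partial^n\circ\alpha_j:\ A_j\longrightarrow B_j\otimes H^n(X,L^{-n-1})
\end{equation}
is zero for every $j$. Then
$$
\rk(Z_j)\geq\sum_{l=0}^n\binom{n}{l}\left(\dim A_{j-l}+\dim B_{j-l}\right).
$$
\end{proposition}
\begin{proof}
We work in characteristic $p$, as in \S\ref{sec: reduction}. Put
$$
G=\O_X(q,2q,\ldots,nq),\qquad Z_j^q(t)=\Fr^\ast Z_j\otimes L^{qt}\otimes G,\qquad
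N_q=e\,n!\,q^n ,
$$
and write $\approx$ for equality up to $O(q^{n-1})$. By Lemma \ref{lem: asymptotic},
\begin{equation}\label{eq: ulrich}
h^0(G)\approx h^n(G\otimes L^{-q(n+1)})\approx N_q,\qquad
h^i(G\otimes L^{qt})\approx0\quad\mbox{for all $i$ and }-n\leq t\leq-1 .
\end{equation}
Pull (\ref{eq: syzygies}) back by $\Fr$ and tensor with $L^{qt}\otimes G$. By
(\ref{eq: ulrich}), for $-n+1\leq t\leq0$ and every $i\in\ZZ$, the connecting map
\begin{equation}\label{eq: connecting}
H^i(Z_j^q(t))\longrightarrow H^{i+1}(Z_{j+1}^q(t-1))
\end{equation}
has kernel and cokernel of dimension $\approx0$.

\begin{claim}\label{claim: binomial}
$\displaystyle \rk(Z_j)\,N_q\approx\sum_{l=0}^n\binom{n}{l}\,h^0(Z_{j-l}^q(0))$.
\end{claim}
\begin{proof}[Proof of the Claim]
Let $0\leq l\leq n$. Using (\ref{eq: connecting}) in both directions we get
$$
h^i(Z_j^q(-l))\approx h^{i-l}(Z_{j-l}^q(0))\approx h^{i-l+n}(Z_{j-l+n}^q(-n)).
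$$
The middle term is zero for $i<l$, and the last one is zero for $i>l$. Hence
$$
\chi(Z_j^q(-l))\approx(-1)^l\,h^0(Z_{j-l}^q(0)).
$$
On the other hand, $\chi(Z_j^q(t))$ is a polynomial in $t$ of degree at most $n$, in
which $t^n$ has coefficient $\rk(Z_j)\,e\,q^n$. Its $n$-th finite difference
$\sum_l(-1)^l\binom{n}{l}\chi(Z_j^q(-l))$ is therefore equal to $\rk(Z_j)\,N_q$.
\end{proof}

\begin{claim}\label{claim: corners}
$h^0(Z_j^q(0))\geq(\dim A_j+\dim B_j)\,N_q-O(q^{n-1})$.
\end{claim}
\begin{proof}[Proof of the Claim]
Consider the composition
$$
\psi:H^0(Z_j^q(0))\longrightarrow H^n(Z_{j+n}^q(-n))\longrightarrow
B_j\otimes H^n(G\otimes L^{-q(n+1)}).
$$
The first arrow consists of $n$ maps (\ref{eq: connecting}), so its cokernel has
dimension $\approx0$. The second is induced by $\Fr^\ast\beta_j$, and it is surjective
because $H^n$ is right exact. Thus $\rk(\psi)\approx\dim(B_j)\,N_q$.

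The map $\Fr^\ast\alpha_j$ embeds $A_j\otimes H^0(G)$ in $H^0(Z_j^q(0))$. Connecting
homomorphisms commute with pull-back and with multiplication by sections of $G$. So on
this subspace $\psi$ is the cup product with $\Fr^\ast\tau_j=0$. Hence
$\dim\ker(\psi)\geq\dim(A_j)\,h^0(G)$, and we conclude by (\ref{eq: ulrich}).
\end{proof}

Now combine the two claims, divide by $N_q$ and let $q\rightarrow\infty$.
\end{proof}

\begin{remark}
The hypothesis $\tau_j=0$ cannot be dropped. For the Koszul complex on $\PP^n$ we have
$Z_j=\Omega^j(j)$, of rank $\binom{n}{j}$, and one can take $A_0=B_0=\CC$. In this
case $\tau_0$ is an isomorphism.
\end{remark}

\subsection{Complexes with arbitrary twists}
The next statement is needed only for Jordan blocks of odd size.

\begin{proposition}\label{prop: twists}
Let $C_\bullet$ be an exact complex with $C_j=\bigoplus_{t\in T_j}L^{-t}$, where $T_j$
is a finite list of integers. Assume that $\ker(C_0\rightarrow C_{-1})$ has a nowhere
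vanishing section. Then, for any positive integers $a_1,\ldots,a_n$,
$$
a_1\cdots a_n\ \leq\ \sum_{j=1}^{n+1}\ \sum_{t}\ \prod_{i=1}^n|a_i-t| ,
$$
where the inner sum is over those $t\in T_j$ which exceed exactly $j-1$ of the $a_i$.
\end{proposition}
\begin{proof}
We again work in characteristic $p$. Put $G=\O_X(qa)$ and
$K_j=\Fr^\ast\ker(C_j\rightarrow C_{j-1})\otimes G$. The exact sequences
$0\rightarrow K_j\rightarrow\Fr^\ast C_j\otimes G\rightarrow K_{j-1}\rightarrow0$ give
$$
h^{j-1}(K_{j-1})\leq h^{j-1}(\Fr^\ast C_j\otimes G)+h^j(K_j).
$$
Since $G\subseteq K_0$ and $h^{n+1}(K_{n+1})=0$, it follows that
$h^0(G)\leq\sum_{j=1}^{n+1}h^{j-1}(\Fr^\ast C_j\otimes G)$. Divide by $e\,q^n$ and
apply Lemma \ref{lem: asymptotic}.
\end{proof}

\section{Families of type $(2^m)$}\label{sec: main}
\begin{definition}
A family $\varphi$ of type $(2^m)$ is \emph{graded} if there is a $\Gamma\in\End(U)$
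with $\Gamma^2=1$ and $\varphi\Gamma=-\Gamma\varphi$.
\end{definition}
A graded family is the same thing as an exact $2$-periodic complex given by two
$m\times m$ matrices of sections of $L$.

\begin{theorem}\label{thm: main}
Let $\varphi$ be a family of type $(2^m)$ on a projective variety of dimension
$n\geq1$. Then:
\begin{enumerate}[(i)]
\item $m^2\geq2^{n-1}$;
\item if $\varphi$ is graded, $m^2\geq2^{n}$.
\end{enumerate}
\end{theorem}

The proof takes the rest of the section, and we keep Assumption \ref{ass: cover}. We
treat the two parts together by putting
$$
\mathcal{Z}=\{1\}\ \mbox{ in case (i)},\qquad \mathcal{Z}=\{1,\Gamma\}\ \mbox{ in case (ii)}.
$$

\subsection{Local homotopies}
Let $F=\ker(\varphi)\subset U\otimes\O_X$ and let
$\pi:U\otimes\O_X\rightarrow Q$ be the quotient by $F$. The family induces an
isomorphism $\bar\varphi:Q\rightarrow F\otimes L$. Every $w\in\mathcal{Z}$ preserves
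$F$, and we denote by $\bar w$ the induced endomorphism of $Q$.

By a \emph{splitting}, over an open set or at a point, we mean a right inverse $s$ of
$\pi$ such that $ws=s\bar w$ for all $w\in\mathcal{Z}$. Splittings exist over every
affine open set; in case (ii) one averages over $\mathcal{Z}$. To a splitting $s$ we
associate the local section
\begin{equation}\label{eq: theta}
\theta=s\circ\bar\varphi^{-1}\circ(1-s\pi)
\end{equation}
of $\End(U)\otimes L^{-1}$. We have $\varphi\theta=1-s\pi$ and $\theta\varphi=s\pi$,
hence
\begin{equation}\label{eq: homotopy}
\varphi\theta+\theta\varphi=1 .
\end{equation}

\subsection{The complex of commutators and anticommutators}\label{sec: commutators}
For $j\in\ZZ$ define
$$
d_j:\End(U)\otimes L^{-1}\rightarrow\End(U)\otimes\O_X,\qquad
d_j(u)=\varphi u+(-1)^ju\varphi ,
$$
and let $Z_j\subset\End(U)\otimes\O_X$ be defined by the condition
$\varphi u=(-1)^ju\varphi$. The kernel of $d_j$ is $Z_{j+1}\otimes L^{-1}$. Its image
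lies in $Z_j$, because $\varphi^2=0$. Moreover, for $u\in Z_j$ we get
$d_j(\theta u)=u$ from (\ref{eq: homotopy}). The same holds on each fiber. So the $Z_j$
are vector bundles, depending only on the parity of $j$, and we have exact sequences
\begin{equation}\label{eq: end}
0\rightarrow Z_{j+1}\otimes L^{-1}\rightarrow\End(U)\otimes L^{-1}
\stackrel{d_j}{\longrightarrow}Z_j\rightarrow0 .
\end{equation}
In particular
\begin{equation}\label{eq: ranks}
\rk(Z_0)+\rk(Z_1)=4m^2 .
\end{equation}

We call $1$ even and $\Gamma$ odd. An element $z\in\mathcal{Z}$ with the same parity as
$j$ is a nowhere vanishing section of $Z_j$. It also defines a linear form on $Z_j$.
Indeed, for every $u$,
\begin{equation}\label{eq: trace}
\tr\left(z\,d_{j+1}(u)\right)=\tr\left((z\varphi-(-1)^j\varphi z)\,u\right)=0 .
\end{equation}
Thus $u\mapsto\tr(zu)$ vanishes on $Z_{j+1}$, and by (\ref{eq: end}) it induces a
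surjection
$$
\tr_z:Z_j\longrightarrow L^{-1},\qquad \tr_z(d_j(u))=\tr(zu).
$$

\subsection{Independence of the identity and the trace}
\begin{lemma}\label{lem: vanishing}
Let $z,z'\in\mathcal{Z}$ have the parities of $j$ and $j+n$ respectively. Then
$$
\tr_{z'}(\partial^n z)=0\quad\mbox{in } H^n(X,L^{-n-1}).
$$
\end{lemma}
\begin{proof}
Put $w=zz'\in\mathcal{Z}$. Let $s_0,s_1,\ldots$ be splittings over a common open set or
at a common point, and let $\theta_0,\theta_1,\ldots$ be given by (\ref{eq: theta}). If
we move $\varphi$ to the right by means of (\ref{eq: homotopy}) and use
$\varphi z=(-1)^jz\varphi$, we find for every $l\geq0$
\begin{equation}\label{eq: zigzag}
d_{j+l}(\theta_0\cdots\theta_l\,z)=
\sum_{i=0}^l(-1)^i\,\theta_0\cdots\widehat{\theta_i}\cdots\theta_l\,z .
\end{equation}

Choose a finite affine open cover of $X$, with a splitting $s_\alpha$ on each member.
Let $c^l$ be the \v{C}ech cochain
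$(\theta_{\alpha_0}\cdots\theta_{\alpha_l}\,z)$, indexed by all $(l+1)$-tuples. Then
(\ref{eq: zigzag}) says that $d_j(c^0)=z$ and that $d_{j+l}(c^l)$ is the \v{C}ech
coboundary of $c^{l-1}$. Therefore $\partial^nz$ is represented, up to sign, by
$d_{j+n}(c^n)$. So the class in the statement is represented, up to sign, by the cocycle
\begin{equation}\label{eq: cocycle}
\tau_{\alpha_0\ldots\alpha_n}=\tr(w\,\theta_{\alpha_0}\cdots\theta_{\alpha_n}).
\end{equation}

Fix a point $x\in X$ and a basis of $L_x$. In case (i), let $M=\End(Q_x)$ and
$K=\mathrm{GL}(Q_x)$. In case (ii), let $M$ be the space of endomorphisms of $Q_x$
anticommuting with $\bar\Gamma$, and let $K$ be the centralizer of $\bar\Gamma$ in
$\mathrm{GL}(Q_x)$. In both cases $K$ is reductive, it is a structure group for $Q$, and
it acts on $M$ by conjugation. For two splittings put
$$
\varepsilon_{\alpha\beta}=\bar\varphi^{-1}\circ(s_\beta-s_\alpha).
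$$
This is a local section of $\End(Q)\otimes L^{-1}$, and it takes values in $M$ in any
frame adapted to $K$. We have
$\varepsilon_{\alpha\beta}+\varepsilon_{\beta\gamma}=\varepsilon_{\alpha\gamma}$.
Finally, consider the polynomial on $M^n$
$$
P(a_1,\ldots,a_n)=-\tr\left(\bar w\,a_1\cdots a_n\,(a_1+\cdots+a_n)\right).
$$
It is $K$-invariant and homogeneous of degree $n+1$.

\begin{claim}\label{claim: formula}
$\tr(w\,\theta_0\cdots\theta_n)=P(\varepsilon_{01},\varepsilon_{12},\ldots,\varepsilon_{n-1,n})$.
\end{claim}
\begin{proof}[Proof of the Claim]
Since $(1-s_\alpha\pi)s_\beta=s_\beta-s_\alpha$, we have
$$
\theta_0\cdots\theta_n=
s_0\,\varepsilon_{01}\cdots\varepsilon_{n-1,n}\,\bar\varphi^{-1}(1-s_n\pi).
$$
By $ws_0=s_0\bar w$ and the cyclic invariance of the trace, the left-hand side of the
claim equals
$\tr(\bar w\,\varepsilon_{01}\cdots\varepsilon_{n-1,n}\,\varepsilon_{n0})$. It remains to
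note that $\varepsilon_{n0}=-(\varepsilon_{01}+\cdots+\varepsilon_{n-1,n})$.
\end{proof}

Let $\delta$ be the coboundary of the additive group $M$ with trivial coefficients. It
sends a polynomial $R$ on $M^l$ to the polynomial
\begin{align*}
(\delta R)(a_1,\ldots,a_{l+1})={}&R(a_2,\ldots,a_{l+1})
+\sum_{i=1}^l(-1)^iR(a_1,\ldots,a_i+a_{i+1},\ldots,a_{l+1})\\
&+(-1)^{l+1}R(a_1,\ldots,a_l).
\end{align*}

\begin{claim}\label{claim: primitive}
$P=\delta R$ for some $K$-invariant polynomial $R$ on $M^{n-1}$, homogeneous of degree
$n+1$.
\end{claim}
\begin{proof}[Proof of the Claim]
Given $a_1,\ldots,a_{n+1}\in M$, choose a splitting $s_0$ at $x$ and put
$s_i=s_{i-1}+\bar\varphi\,a_i$. These are splittings at $x$, with
$\varepsilon_{i-1,i}=a_i$. Take $l=n+1$ in (\ref{eq: zigzag}), multiply by $z'$ and take
traces. The left-hand side gives zero by (\ref{eq: trace}). The right-hand side gives
$(\delta P)(a_1,\ldots,a_{n+1})$ by Claim \ref{claim: formula}. So $\delta P=0$.

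In characteristic zero, the complex of polynomial cochains of $M$ is the graded dual of
the bar complex computing
$\mathrm{Tor}^{\mathrm{Sym}(M)}_\bullet(\CC,\CC)=\bigwedge^\bullet M$. Its $n$-th
cohomology is therefore concentrated in polynomial degree $n$. As $P$ has degree $n+1$,
it is the coboundary of a homogeneous polynomial of that degree. Since $K$ is reductive
and $\delta$ is $K$-equivariant, we can choose this polynomial to be invariant.
\end{proof}

By invariance and homogeneity, the expressions
$R(\varepsilon_{\alpha_0\alpha_1},\ldots,\varepsilon_{\alpha_{n-2}\alpha_{n-1}})$ do not
depend on the choice of frames and form an $(n-1)$-cochain with values in $L^{-n-1}$. By
the two claims and the additivity of $\varepsilon$, its \v{C}ech coboundary is the
cocycle (\ref{eq: cocycle}).
\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorem \ref{thm: main}]
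We apply Proposition \ref{prop: linear} to the sequences (\ref{eq: end}). Note that
$\mathcal{Z}$ has at most one element of each parity.

If some $z\in\mathcal{Z}$ has the parity of $j$, let $A_j=\CC$ and let $\alpha_j$ be the
section $z$; otherwise let $A_j=0$. If some $z'\in\mathcal{Z}$ has the parity of $j+n$,
let $B_j=\CC$ and $\beta_j=\tr_{z'}$; otherwise let $B_j=0$. All the maps
(\ref{eq: tau}) vanish, by Lemma \ref{lem: vanishing}.

The number $b_j=\dim A_j+\dim B_j$ depends only on the parity of $j$, and
$b_0+b_1=2\,\#\mathcal{Z}$. Since $n\geq1$, Proposition \ref{prop: linear} yields
$$
\rk(Z_j)\geq2^{n-1}(b_0+b_1)=2^n\,\#\mathcal{Z}\qquad\mbox{for every } j .
$$
By (\ref{eq: ranks}) we obtain $4m^2\geq2^{n+1}\,\#\mathcal{Z}$. This is (i) for
$\#\mathcal{Z}=1$ and (ii) for $\#\mathcal{Z}=2$.
\end{proof}

\begin{remark}
In case (i) with $n$ odd, for each $j$ one of the spaces $A_j$, $B_j$ is zero, so Lemma
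\ref{lem: vanishing} is not needed. Hence for $n$ odd the inequality
$m\geq2^{(n-1)/2}$ holds over algebraically closed fields of every characteristic.
\end{remark}

\section{Other Jordan types}\label{sec: other}
\subsection{Blocks of equal size}
\begin{proposition}\label{prop: rectangular}
Let $\varphi$ be a family of type $(d^m)$, with $d\geq2$, on a projective variety of
dimension $n\geq1$, and put $\rho=dm$.
\begin{enumerate}[(i)]
\item If $d$ is even, then $\rho^2\geq2^{n+1}$.
\item If $d$ is odd, then $\rho^2\geq2^n/(14\,n^{3/2})$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) The power $\varphi^{d/2}$ is a family of type $(2^{\rho/2})$ for the line bundle
$L^{d/2}$. So Theorem \ref{thm: main} applies.

(ii) Write $d=2k+1$ and keep Assumption \ref{ass: cover}. Let $E_\bullet$ be the complex
with
$$
E_{2i}=U\otimes L^{-id},\qquad E_{2i+1}=U\otimes L^{-id-k},
$$
and with differentials $\varphi^k:E_{2i+1}\rightarrow E_{2i}$ and
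$\varphi^{k+1}:E_{2i+2}\rightarrow E_{2i+1}$. It is exact, since all the Jordan blocks
have size $d$. Let $C_\bullet$ be the complex of its endomorphisms that commute with the
periodicity $E_{j+2}=E_j\otimes L^{-d}$. Thus
$$
C_j=\mathcal{H}om(E_0,E_j)\oplus\mathcal{H}om(E_1,E_{j+1})
=\End(U)\otimes\left(L^{-t_j^-}\oplus L^{-t_j^+}\right),
$$
where $t_j^-=\lfloor jd/2\rfloor$ and $t_j^+=\lceil jd/2\rceil$. Note that
$t_j^+<t_{j+1}^-$. On each fiber $E_\bullet$ has a periodic contracting homotopy, so
$C_\bullet$ is exact. The identity is a nowhere vanishing cycle in $C_0$.

Fix an even integer $h$ with $2\leq h\leq n+1$, and apply Proposition
\ref{prop: twists} with
$$
a=(t_1^-,\ldots,t_{h-1}^-,\,t_{h+1}^+,\ldots,t_{n+1}^+).
$$
Let $1\leq j\leq n+1$ with $j\neq h$, and let $t\in\{t_j^-,t_j^+\}$. If $t$ is an entry
of $a$, it contributes zero. If not, it exceeds exactly $j$ entries when $j<h$, and
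exactly $j-2$ entries when $j>h$. So only $j=h$ contributes, and
$$
2\rho^2\ \geq\ \prod_{i=1}^n\frac{a_i}{|a_i-hd/2|}
\ \geq\ \prod_{j<h}\frac{j-\eta_j}{h-j+\eta_j}\ \prod_{j>h}\frac{j}{j-h+\eta_j},
$$
where $\eta_j=1/d\leq1/3$ for $j$ odd and $\eta_j=0$ for $j$ even. With all the $\eta_j$
equal to zero, the last expression would be $\binom{n+1}{h}$. Using
$1/(1+x)\geq1-x$, we deduce
$$
2\rho^2\ \geq\ \binom{n+1}{h}\prod_{\substack{1\leq l\leq n\\ l\ \mathrm{odd}}}
\left(1-\frac1{3l}\right)^3
\ \geq\ \frac8{27}\binom{n+1}{h}\prod_{\substack{3\leq l\leq n\\ l\ \mathrm{odd}}}
\left(1-\frac1l\right)
\ \geq\ \frac8{27\sqrt n}\binom{n+1}{h}.
$$
The last step uses $(1-1/l)^2\geq(l-2)/l$. There are at most $n$ possible values of $h$,
and the corresponding binomial coefficients add up to $2^n-1$. So we can choose $h$ with
$\binom{n+1}{h}\geq2^{n-1}/n$, and (ii) follows.
\end{proof}

\subsection{Square-zero matrices of any rank}
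\begin{proposition}\label{prop: square zero}
Let $\varphi$ be a family of type $(2^m,1^s)$, with $m\geq1$, on a projective variety of
dimension $n\geq1$, and put $\rho=2m+s$. Then $n+1\leq2(s+1)^2\log_2(2\rho)$.
\end{proposition}
\begin{proof}
Regard $T=U\oplus U$ as a super vector space of dimension $(\rho|\rho)$, with the odd
operator $D=\left(\begin{smallmatrix}0&\varphi\\ \varphi&0\end{smallmatrix}\right)$. We
have $D^2=0$, and at every point $x$ the homology $H_x$ of $D$ has dimension $(s|s)$.

Let $\kappa$ be the square partition with $s+1$ parts equal to $s+1$. The Schur functor
$S_\kappa(T)$ is a direct summand of the super tensor power $T^{\otimes(s+1)^2}$. It is
stable under the tensor product differential, whose entries are sections of $L$. By the
K\"unneth formula, its homology at $x$ is $S_\kappa(H_x)$.

By the hook theorem of A.~Berele and A.~Regev \cite{berele-regev}, the space
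$S_\kappa(\CC^{a|b})$ is nonzero if and only if $\kappa_{a+1}\leq b$. Hence
$S_\kappa(H_x)=0$ for all $x$, while $S_\kappa(T)\neq0$. So $S_\kappa(T)$ carries a family
all of whose Jordan blocks have size two. Theorem \ref{thm: main} gives
$$
2^{n+1}\leq\left(\dim S_\kappa(T)\right)^2\leq(2\rho)^{2(s+1)^2}.\qedhere
$$
\end{proof}

\section{Examples}\label{sec: examples}
The following constructions are classical (see \cite{childs}, \cite{ottaviani} and
\cite{westwick}). We recall them in order to compare them with the bounds above.

\begin{example}[$\lambda=(d^m)$, $m=d^{k-1}$, $n=2k-1$]\label{ex: fermat}
Let $\omega$ be a primitive $d$-th root of unity. Choose $d\times d$ matrices $S_1,S_2$
with $S_1^d=S_2^d=1$ and $S_1S_2=\omega S_2S_1$, and let $S_3$ be a multiple of
$S_1^{-1}S_2$ with $S_3^d=1$. Start from the list consisting of the $1\times1$ identity
matrix, and replace $k\geq1$ times a list $(e_i)$ by
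$$
(S_1\otimes1,\ S_2\otimes1,\ S_3\otimes e_1,\ S_3\otimes e_2,\ \ldots).
$$
We obtain matrices $e_1,\ldots,e_{2k+1}$ of size $d^k$, with $e_i^d=1$ and
$e_ie_j=\omega e_je_i$ for $i<j$. Then $\varphi=\sum_ix_ie_i$ satisfies
$\varphi^d=\sum_ix_i^d$. Differentiating this identity, we get
$$
\sum_{l=0}^{d-1}\varphi^l\,e_i\,\varphi^{d-1-l}=d\,x_i^{d-1}.
$$
Hence, at every point of the Fermat hypersurface $X\subset\PP^{2k}$ of degree $d$, we have
$\varphi^d=0$ and $\ker(\varphi)\subseteq\mathrm{Im}(\varphi^{d-1})$. So $\varphi$ is a
family of type $(d^m)$ on $X$. Taking direct sums, we see that $c((d^m))\geq2k-1$ whenever
$d^{k-1}$ divides $m$.
\end{example}

\begin{example}[Equality in Theorem \ref{thm: main}]\label{ex: clifford}
Take $d=2$ in Example \ref{ex: fermat}. We get a family of type $(2^m)$, with
$m=2^{k-1}$, on a quadric of dimension $n=2k-1$. Here $m^2=2^{n-1}$.

For $k\geq2$, restrict this family to the hyperplane section $x_{2k+1}=0$, which is a
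quadric of dimension $n=2k-2$. The restriction is graded by $\Gamma=e_{2k+1}$, and now
$m^2=2^n$.
\end{example}

\begin{example}[$\lambda=(2^m,1^s)$, $n=s$]\label{ex: toeplitz}
Multiplication by a nonzero binary form of degree $s$ embeds $H^0(\PP^1,\O(m-1))$ in
$H^0(\PP^1,\O(m-1+s))$. On the direct sum of these two spaces we obtain a family of type
$(2^m,1^s)$ parameterized by $\PP^s$. So a bound as in Proposition
\ref{prop: square zero} has to depend on $s$.
\end{example}

\section{Summary results}\label{sec: summary}
Putting together Sections \ref{sec: main}, \ref{sec: other} and \ref{sec: examples}, we
have the following:

\begin{theorem}
The number $c=c(\lambda)$ satisfies the bounds of Table \ref{tab: bounds}, where $v_d(m)$
is the largest $v$ such that $d^v$ divides $m$. In particular,
$$
c((2^m))=2\log_2m+1\qquad\mbox{if $m$ is a power of two.}
$$
\end{theorem}

\begin{table}[htbp]
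\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
$\lambda$ & Lower bound & Upper bound\\
\hline\hline
$(2^m)$ & $c\geq2v_2(m)+1$ & $c\leq2\log_2m+1$\\
\hline
$(d^m)$, $d$ even & $c\geq2v_d(m)+1$ & $c\leq2\log_2\rho-1$\\
\hline
$(d^m)$, $d\geq3$ odd & $c\geq2v_d(m)+1$ & $2^c\leq14\,c^{3/2}\rho^2$\\
\hline
$(2^m,1^s)$ & $c\geq s$ & $c\leq2(s+1)^2\log_2(2\rho)-1$\\
\hline
\end{tabular}
\caption{Largest dimension of a complete subvariety of $\PP(\Orb_\lambda)$.}
\label{tab: bounds}
\end{table}

\begin{corollary}
Let $\mathcal{S}$ and $\mathcal{Q}$ be the tautological subbundle and quotient bundle on
the Grassmannian of $m$-dimensional subspaces of $\CC^{2m}$. Let $X$ be a closed
subvariety on which $\mathcal{Q}|_X\simeq\mathcal{S}|_X\otimes L$ for some line bundle
$L$. Then $\dim(X)\leq2\log_2m+1$.
\end{corollary}
\begin{proof}
Taking determinants gives $L^m\simeq\O_X(2)$, so $L$ is ample. The composition
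$$
\O_X^{2m}\rightarrow\mathcal{Q}|_X\simeq\mathcal{S}|_X\otimes L\rightarrow L^{\oplus2m}
$$
is a family of type $(2^m)$.
\end{proof}

\begin{corollary}
Let $Y$ be a projective variety of dimension $n\geq2$, let $L$ be ample on $Y$, and let
$f:Y'\rightarrow Y$ be the double cover $t^2=g$ defined by a nonzero section $g$ of
$L^2$. If $E$ is a nonzero vector bundle on $Y'$ such that $f_\ast E$ is trivial, then
$\rk(E)\geq2^{n/2-1}$.
\end{corollary}
\begin{proof}
Write $f_\ast E=U\otimes\O_Y$. Multiplication by $t$ is a map
$U\otimes\O_Y\rightarrow U\otimes L$. At a zero of $g$ it makes $U$ a free
$\CC[t]/(t^2)$-module of rank $r=\rk(E)$. So it is a family of type $(2^r)$ on each
irreducible component of the branch divisor, which has dimension $n-1$. Now apply Theorem
\ref{thm: main}.
\end{proof}

For $n$ even this bound is attained by the spinor bundles on a smooth quadric, viewed as a
double cover of $\PP^n$.

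\begin{remark}
We leave two questions open. The first is the value of $c((2^m))$ when $m$ is not a power
of two, for instance whether it is bounded for $m$ odd. The second is whether every
complete subvariety of dimension $2\log_2m+1$ is one of the quadrics of Example
\ref{ex: clifford}.
\end{remark}

\end{document}
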